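\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Adjoint Bergman measures and analytic torsion]{Adjoint Bergman measures, fixed divisors and analytic torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
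Let $L$ be an ample line bundle on a projective manifold $X$. Berman showed that the critical points of the adjoint Donaldson functional are maximizers, unique modulo automorphisms if $L+K_X$ is globally generated. We prove uniqueness among all metrics of finite energy under a weaker condition, which only involves the fixed divisor of $L+K_X$. Under the same condition existence is equivalent to coercivity. An example with a smooth fixed divisor shows that both statements are false in general. We also prove existence for every ample line bundle on a curve of positive genus, and for large powers of a polarization with a constant scalar curvature metric and discrete automorphism group. This settles three conjectures of Berman. The result on curves rests on a determinantal Moser--Trudinger inequality with optimal constant, which also gives the conjecture of Gillet--Soul\'e on determinants of Dolbeault Laplacians for all line bundles on all compact Riemann surfaces.
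\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

K\"ahler--Einstein metrics on a Fano manifold are the extremals of the Ding--Tian functional. They are unique modulo automorphisms \cite{BM}, and they exist exactly when the functional is coercive modulo automorphisms \cite{DR}. On the two-sphere their extremal property is the Moser--Trudinger--Onofri inequality.

For an arbitrary ample line bundle $L$, Berndtsson \cite{Bo1} introduced an analogous functional $\cF$, built from the Gram determinant of $H^0(X,L+K_X)$. The main theorem of Berman's paper \cite{B} says that critical K\"ahler potentials maximize $\cF$ and that, if $L+K_X$ is globally generated, smooth maximizers are unique modulo automorphisms. It leaves open what happens when there are base points, and when critical points exist. On the second question three conjectures are made in \cite[Section 4.4]{B}:
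\begin{itemize}
\item[(I)] If $\Aut_0(X)$ is trivial and $c_1(L)$ contains a metric of constant scalar curvature, then $kL$ has a critical point for large $k$, and these converge smoothly to that metric.
\item[(II)] Every ample line bundle on a curve of positive genus has a critical point.
\item[(III)] If $\Aut_0(X)$ is trivial and there is a critical K\"ahler potential, then $\cF$ is coercive.
\end{itemize}
One motivation for (II) is the conjecture of Gillet--Soul\'e \cite{GS}. For a line bundle on a curve it predicts that the regularized determinant of the Dolbeault Laplacian stays bounded above when the Hermitian metric on the bundle varies.

\subsection{The present paper}

We show that only the divisorial part of the base locus can obstruct uniqueness, and that it sometimes does. We then prove (I), (II) and (III), as well as the conjecture of Gillet--Soul\'e for line bundles on curves.

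\subsection{Setup and statement of the main results}

Let $X$ be a connected projective manifold of dimension $n$ and $L$ an ample line bundle with $N:=\dim H^0(X,L+K_X)\geq1$. Fix a smooth weight $\psi_0$ on $L$ with $\omega_0:=dd^c\psi_0>0$, where $dd^c=\frac{i}{2\pi}\partial\db$. A function $u$ is identified with the weight $\phi=\psi_0+u$. Put $\omega_u=\omega_0+dd^cu$, $V=\int\omega_0^n$ and
\[
\MA(u)=\frac{\omega_u^n}{V},\qquad
\cE(u)=\frac1{(n+1)V}\sum_{j=0}^n\int_Xu\,\omega_u^j\wedge\omega_0^{n-j},\qquad
J(u)=\int_Xu\MA(0)-\cE(u).
\]
We write $\cH$ for the space of K\"ahler potentials and $\cE^1$ for the space of $\omega_0$-psh functions of finite energy \cite{GZ}.

For $s,s'\in H^0(X,L+K_X)$ let $s\bar s'e^{-\phi}$ denote the measure $i^{n^2}s\wedge\bar s'e^{-\phi}$, and let $\langle s,s'\rangle_\phi$ be its total mass. With $(s_i^0)$ an orthonormal basis for $\psi_0$, set
\[
\cL(u)=-\frac1N\log\det\langle s_i^0,s_j^0\rangle_{\psi_0+u},\qquad\cF=\cE-\cL .
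\]
The differential of $\cL$ at $u$ is the Bergman measure $\beta_u=N^{-1}\sum|s_i|^2e^{-\phi}$, where $(s_i)$ is orthonormal for $\phi$. We call $u\in\cE^1$ \emph{critical} if
\begin{equation}\label{eq:crit}
\MA(u)=\beta_u .
\end{equation}
Let $G=\Aut_0(X,L)$ be the identity component of the automorphism group of $(X,L)$, modulo fiberwise scalings. It acts on $\cE^1/\R$.

Let $D$ be the fixed divisor of the linear system $|L+K_X|$. Our hypothesis is that a meromorphic vector field with poles bounded by $D$ has no poles:
\begin{equation}\tag{H}
H^0(X,T_X\otimes\mathcal O(D))=H^0(X,T_X).
\end{equation}
It holds trivially when the base locus has codimension at least two. It also holds for every $L$ on a curve or an abelian variety (Lemma \ref{lem:H}).

\begin{thm}\label{thm:main}
Let $L$ be ample with $N\ge1$.
\begin{itemize}
\item[(a)] The critical points are exactly the maximizers of $\cF$ on $\cE^1$. They are continuous on $X$, and smooth with $\omega_u>0$ outside the base locus of $L+K_X$.
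\end{itemize}
If moreover {\rm(H)} holds, then:
\begin{itemize}
\item[(b)] Any two critical points agree modulo constants and the action of $G$.
\item[(c)] A critical point exists if and only if there are $\delta,C>0$ such that
\begin{equation}\label{eq:coer}
\cF(u)\le-\delta\inf_{g\in G}J(g\cdot u)+C\qquad\text{for all }u\in\cE^1 .
\end{equation}
\end{itemize}
\end{thm}

If there is a critical point in $\cH$, then $L+K_X$ is globally generated by \eqref{eq:crit}. Hence (c) contains conjecture (III). The next theorem shows that ``codimension at least two'' is optimal.

\begin{thm}\label{thm:example}
There are a projective manifold $X$ of dimension $12$ with $H^0(X,T_X)=0$ and an ample line bundle $L$ with the following properties. The base locus of $L+K_X$ is a smooth connected divisor. The functional $\cF$ has a family $(u_c)_{c>0}$ of smooth maximizers, distinct modulo constants, on which $J$ is unbounded. Thus both {\rm(b)} and {\rm(c)} fail.
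\end{thm}

We turn to existence. On a curve write $\Dir(u)=\frac12\int du\wedge d^cu$ for $u$ in the Sobolev space $W^{1,2}(X)$.

\begin{thm}\label{thm:MT}
Let $X$ be a compact Riemann surface with a smooth area form $dA$ of mass one. Let $s_1,\dots,s_N$ be linearly independent holomorphic sections of any smooth Hermitian line bundle $(F,h)$. There is a constant $C$ such that
\[
\log\det\Big(\int_Xh(s_i,s_j)e^{-u}dA\Big)\le\frac N{N+1}\Dir(u)-N\int_Xu\,dA+C
\]
for all $u\in W^{1,2}(X)$. In no case can the constant $N/(N+1)$ be lowered.
\end{thm}

\begin{cor}\label{cor:curves}
Let $X$ be a curve of genus $g\ge1$ and let $d=\deg L\ge1$. Then
\[
\cF(u)\le-\frac g{d(d+g)}\Dir(u)+C\qquad\text{on }W^{1,2}(X),
\]
with optimal coefficient. There is exactly one critical point modulo constants. It is smooth, it maximizes $\cF$ on $W^{1,2}(X)$, and it lies in $\cH$ if $d\ge2$.
\end{cor}

This proves (II). Conjecture (I) is contained in the following theorem.

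\begin{thm}\label{thm:largek}
Assume that $\omega_0$ has constant scalar curvature and that $\Aut_0(X,L)$ is trivial. For all large $k$ there is a unique $u_k\in\cH$ with $\int u_k\,\omega_0^n=0$ such that the weight $k(\psi_0+u_k)$ on $kL$ is critical. It has an asymptotic expansion $u_k\sim\sum_{j\ge1}k^{-j}f_j$ in $C^\infty(X)$. In particular $\omega_{u_k}\to\omega_0$ smoothly.
\end{thm}

\subsection{Application to analytic torsion}

Fix a conformal metric on a compact Riemann surface $X$ and a Hermitian holomorphic line bundle $(F,h)$. Let $\det\Delta_u$ be the zeta-regularized product of the non-zero eigenvalues of $\db^*\db$ for the metric $e^{-u}h$.

\begin{cor}\label{cor:GS}
Let $m=\max\{h^0(F),h^1(F)\}$. There is a constant $C$ such that
\[
\log\frac{\det\Delta_u}{\det\Delta_0}\le-\frac1{m+1}\Dir(u)+C\big(1+\Dir(u)^{1/2}\big)
\]
for all smooth $u$. The determinant is therefore bounded above. Its supremum is attained at a smooth metric.
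\end{cor}

There is no restriction on the genus or the degree. We do not treat the conjecture of \cite{GS} in higher rank or higher dimension.

\subsection{Further relations to previous results}

Theorem \ref{thm:main}(a) is a routine combination of \cite{B} with the variational method of \cite{BBGZ}. Uniqueness in $\cE^1$ for globally generated $L+K_X$ is noted in \cite{B} when $G$ is trivial, and is asked there for general $G$. Berndtsson \cite{Bo2} later found how to treat the equality case of his convexity theorem along paths that are merely bounded, for $L=-K_X$ and, in his Section 9, for base point free adjoint bundles. See also \cite[Theorem 5.7]{HTW}, where base points are again excluded. Li--Sun--Wang--Zhou \cite{LSWZ} have recently removed the boundedness assumption for $-K_X$ and proved uniqueness for K\"ahler--Einstein equations with a \emph{positive} twisting current. A fixed divisor contributes a \emph{negative} twist: for $N=1$ equation \eqref{eq:crit} reads $\operatorname{Ric}\omega_u=\omega_u-[D]$. Our proof of (b) adapts the method of \cite{Bo2}. The passage from (b) to (c) is the argument of Darvas--Rubinstein \cite{DR}.

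The boundedness in Corollary \ref{cor:GS} was proved by Gillet--Soul\'e \cite{GS} when $h^0+h^1\le2$ and by Fang \cite{Fa} on the sphere. Theorem \ref{thm:MT} follows from Fontana's inequality \cite{Fo} when $N=1$. On the sphere it is due to Berman \cite[Corollary 3]{B}, and we use that case in the proof. In higher genus the closest result we know is \cite[Theorem 1.1]{B2}, whose constant is $N/(N+1-g)$ plus an exponentially small error. For $g\ge1$ this is at least $1$, whereas we obtain the corollaries from a constant less than $1$.

Theorem \ref{thm:largek} is an analogue of Donaldson's theorem on balanced metrics \cite{Do}, and the approximate solutions are constructed as there. Equation \eqref{eq:crit} is not a finite dimensional problem, however, and needs a different linear estimate. Ours starts from Berndtsson's expression \cite{Bo1} for the defect in H\"ormander's inequality.

\subsection{Outline of the proofs}

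Along a geodesic of maximizers, each section $s$ of $L+K_X$ produces a vector field with poles bounded by the divisor of $s$. These fields coincide, so their poles are bounded by $D$, and (H) lets us integrate them. In Theorem \ref{thm:example} the poles do occur. The example comes from a double cover of a toric K\"ahler--Einstein manifold whose branch divisor is moved by automorphisms, while its ramification divisor is rigid.

For Theorem \ref{thm:MT} we localize on $X^N$ instead of $X$. Any $N$ points lie in a union of discs, which can be transplanted to the sphere. For Theorem \ref{thm:largek} we bound the Hessian of $-\cF$ below by $c/k$ times a squared Sobolev norm. All losses are then polynomial in $k$, and an approximate solution of high order absorbs them.

\subsection*{Organization}
Section 2 collects the background and treats the equality case in the convexity of $\cL$. Section 3 contains the proofs of Theorems \ref{thm:main}--\ref{thm:MT} and of the corollaries. Theorem \ref{thm:largek} is proved in Section 4.

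\section{Preliminaries: geodesics and functionals}

\subsection{Finite energy and geodesics}

A path $u_t$ is a \emph{psh path} if $(\tau,x)\mapsto\psi_0(x)+u_{\re\tau}(x)$ is psh. We use the following known facts.

\begin{itemize}
\item[(P1)] The sets $\{u\in\cE^1:\sup u\le C,\ \cE(u)\ge-C\}$ are compact in $L^1$. On them $\cE$ is upper semicontinuous, and $u\mapsto e^{-u}\in L^p$ is continuous for every $p<\infty$. Hence $\cL$ is continuous on them. The difference $\sup u-\int u\MA(0)$ is uniformly bounded on $\cE^1$. Every $u\in\cE^1$ is a decreasing limit of elements of $\cH$, and $\cF$ is continuous along such limits. See \cite{BBGZ,BBEGZ}.
\item[(P2)] For $u,v\in\cE^1$ we have $\cE(v)-\cE(u)\le\int(v-u)\MA(u)$. If $f$ is continuous and $P(u+tf)$ is the largest $\omega_0$-psh minorant of $u+tf$, then $\cE(P(u+tf))$ has derivative $\int f\MA(u)$ at $t=0$. See \cite[Sections 2 and 4]{BBGZ}.
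\item[(P3)] Any two points of $\cE^1$ are joined by a psh path, the \emph{geodesic}, along which $\cE$ is affine and which has constant speed for the metric $d_1$. Convergence in $d_1$ means convergence in $L^1$ together with convergence of $\cE$. On $\{\cE=0\}\simeq\cE^1/\R$ the group $G$ acts by $d_1$-isometries, and $J\le Cd_1(0,\cdot)+C$. See \cite{Da} and \cite[Section 5]{DR}. If the endpoints are continuous, the geodesic is continuous on $[0,1]\times X$ and uniformly Lipschitz in $t$; see \cite[Section 2.1]{B} and \cite[Section 2.2]{Bo2}.
\item[(P4)] $\cL$ is convex along psh paths \cite{Bo1}. By decreasing approximation, $\cF$ is concave along all geodesics in $\cE^1$.
\end{itemize}

\subsection{The functional $\cL$}

Fix a K\"ahler metric $g_{p\bar q}$ and a smooth weight $\phi$ on $L$. Identify a section $\xi$ of $T_X\otimes(L+K_X)$ isometrically with the $(L+K_X)$-valued form $\alpha=g_{p\bar q}\xi^pd\bar z^q$. In local coordinates,
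\begin{equation}\label{eq:adj}
\db^*\alpha=-e^{\phi}\partial_p(e^{-\phi}\xi^p).
\end{equation}
The Bochner--Kodaira identity reads
\begin{equation}\label{eq:BK}
\|\db^*\alpha\|^2+\|\db\alpha\|^2=\|\db\xi\|^2+\int_X\phi_{p\bar q}\,\xi^p\overline{\xi^q}\,e^{-\phi}.
\end{equation}
Let $\Pi$ be the orthogonal projection onto $H^0(X,L+K_X)$ and $\Pi^\perp=1-\Pi$. Differentiating the Gram matrix along a smooth path $\phi_t$ gives
\begin{equation}\label{eq:L2}
N\frac{d^2\cL}{dt^2}=\sum_{i=1}^NQ_t(s_i),\qquad Q_t(s):=\int_X\ddot\phi\,|s|^2e^{-\phi}-\|\Pi^\perp(\dot\phi s)\|^2,
\end{equation}
where $(s_i)$ is orthonormal for $\phi_t$. The next lemma is a form of \cite[Theorem 3.1]{Bo2}.

\begin{lem}\label{lem:xi}
Let $\phi_t=\psi_0+u_t$ be a smooth psh path and $s\in H^0(X,L+K_X)$. Let $\xi_t$ correspond to the $\db$-exact solution $\alpha$ of $\db^*\alpha=\Pi^\perp(\dot\phi s)$. Then
\[
\|\xi_t\|\le C\|\dot\phi s\|,\qquad\|\db\xi_t\|^2\le N\|s\|^2\,\frac{d^2\cL}{dt^2},
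\]
where $C$ depends on the path only through $\sup|u_t|$.
\end{lem}

\begin{proof}
Put $\sigma=\Pi^\perp(\dot\phi s)$. The operator $\db$ has closed range for the weight $\psi_0$, and the norms for $\phi_t$ and $\psi_0$ are equivalent. So $\alpha=\db\gamma$ with $\|\gamma\|\le C\|\alpha\|$. Then $\|\alpha\|^2=\langle\gamma,\sigma\rangle$ gives the first bound.

Next,
\[
\|\sigma\|^2=\langle\dot\phi s,\db^*\alpha\rangle=\int_X\dot\phi_{\bar q}\,s\,\overline{\xi^q}\,e^{-\phi}.
\]
Evaluate the Levi form of $\phi_{\tau+\bar\tau}(z)$ on $(s,-\xi)$, integrate, and use \eqref{eq:BK}:
\[
0\le\int_X\ddot\phi|s|^2e^{-\phi}-2\|\sigma\|^2+\big(\|\sigma\|^2-\|\db\xi\|^2\big)=Q_t(s)-\|\db\xi\|^2 .
\]
In particular the Hermitian form $Q_t$ is non-negative, so $Q_t(s)$ is at most $\|s\|^2$ times its trace. Now apply \eqref{eq:L2}.
\end{proof}

\subsection{The equality case in the presence of base points}

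\begin{prop}\label{prop:equality}
Assume {\rm(H)}. Let $u_t$ be a psh path which is continuous on $[0,1]\times X$ and uniformly Lipschitz in $t$. If $\cL(u_t)$ is affine, then $u_0$ and $u_1$ agree modulo constants and $G$.
\end{prop}

\begin{proof}
\emph{Step 1: a vector field for each section.}
Apply Richberg's theorem to $(1-\epsilon)u_t+\epsilon t^2$ on the product of an annulus with $X$, and average over the circle. This gives smooth psh paths $\phi^\nu_t$, $0<t<1$, converging uniformly to $\phi_t=\psi_0+u_t$. Let $I\subset(0,1)$ be a compact interval. By convexity in $t$ we have $\dot\phi^\nu\to\dot\phi$ almost everywhere, and $\limsup_\nu\sup_{I\times X}|\dot\phi^\nu|$ is at most the Lipschitz constant. The convex functions $\cL(\phi_t^\nu)$ converge uniformly to an affine function, so their second derivatives tend to zero in $L^1(I)$.

Fix $s\ne0$ in $H^0(X,L+K_X)$. Let $\xi^\nu$ be given by Lemma \ref{lem:xi} and put $h^\nu=\Pi(\dot\phi^\nu s)$, the projection being taken for $\phi^\nu_t$. Along a subsequence, $\xi^\nu$ and $h^\nu$ converge weakly in $L^2(I\times X)$, for every $I$, to limits $\xi$ and $h$. By the lemma, $\xi_t$ and $h_t$ are holomorphic on $X$ for almost every $t$. Moreover
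\[
\int_I(\|\xi_t\|^2+\|h_t\|^2)\,dt\le C|I|
\]
with $C$ independent of $I$, so both are essentially bounded on $(0,1)$. By \eqref{eq:adj},
\[
-\partial_p(e^{-\phi^\nu}\xi^{\nu,p})=(\dot\phi^\nu s-h^\nu)e^{-\phi^\nu}.
\]
This passes to the limit in the sense of distributions, and the limit equation holds on almost every slice. A bounded psh function has gradient in $L^2_{loc}$, so we may expand the derivative. With $W_t^s=\xi_t/s$ we obtain
\begin{equation}\label{eq:transport}
\dot\phi_t-W_t^s(\phi_t)=\frac{h_t-\partial_p\xi_t^p}{s}=:f_t
\end{equation}
in each chart. The right hand side is holomorphic where $s\ne0$.

\emph{Step 2: the field does not depend on the section.}
Carry out Step 1 for each member of a basis, and let $s,s'$ be two of them. Suppose that $W'=W_t^s-W_t^{s'}$ is not identically zero, at a time $t$ where \eqref{eq:transport} holds for both. Near any point outside a proper analytic subset we can choose coordinates with $W'=\partial/\partial z^1$. By \eqref{eq:transport}, $\partial\phi_t/\partial z^1$ is holomorphic there. The mollifications of $\phi_t$ therefore have degenerate complex Hessian, and $(dd^c\phi_t)^n=0$ near the point. The Monge--Amp\`ere measure of a bounded psh function does not charge analytic sets. Hence $V=0$, a contradiction.

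So there is a single meromorphic field $W_t$, and $sW_t$ is holomorphic for all $s\in H^0(X,L+K_X)$. Its pole order along each prime divisor is at most the multiplicity of that divisor in $D$. By Hartogs' theorem $W_t\in H^0(X,T_X\otimes\mathcal O(D))$, and by (H) it is holomorphic.

\emph{Step 3: integration.}
The left hand side of \eqref{eq:transport} is now in $L^2_{loc}$, so $f_t$ extends holomorphically across $\{s=0\}$. On the complement of the zero section in the dual bundle $L^*$, with fiber coordinate $\zeta$, consider
\[
\Psi_t=\log|\zeta|^2+\phi_t(z),\qquad\widetilde W_t=W_t+f_t\,\zeta\frac\partial{\partial\zeta}.
\]
The function $\Psi_t$ is globally defined. So is $\widetilde W_t$, because it is the unique fiberwise linear lift of $W_t$ with $\widetilde W_t\Psi_t=\dot\Psi_t$. Thus $t\mapsto\widetilde W_t$ is a bounded measurable path in the Lie algebra of the automorphism group of $(X,L)$.

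In this Lie group the equation $\dot F_t=-(\re\widetilde W_t)\circ F_t$, $F_0=\mathrm{id}$, has a Lipschitz solution on $[0,1]$. Since $\Psi$ is real, $\dot\Psi=(\re\widetilde W_t)\Psi$ almost everywhere. Moreover $\Psi\in W^{1,2}_{loc}$, and $(t,y)\mapsto(t,F_t(y))$ is locally bi-Lipschitz. The chain rule gives $\partial_t(\Psi_t\circ F_t)=0$. By continuity $\Psi_1\circ F_1=\Psi_0$.
\end{proof}

\begin{lem}\label{lem:H}
Condition {\rm(H)} holds if $X$ is an abelian variety or a curve.
\end{lem}

\begin{proof}
A fixed divisor satisfies $h^0(D)=1$, which gives (H) when $T_X$ is trivial. On $\PP^1$ we have $D=0$. Let $X$ be a curve of genus $g\ge2$. If $0\le D'\le D$ had degree two, Riemann--Roch would give $h^0(D'-L)=2$. This is impossible since $\deg(D'-L)\le1$. So $\deg D\le1$, and $T_X\otimes\mathcal O(D)$ has degree at most $3-2g<0$.
\end{proof}

\section{Proofs of the main results}

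\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection*{Regularity}
Let $u$ be critical. By (P1), $\beta_u$ has a density in $L^2$. Ko\l odziej's theorem \cite{K} and uniqueness for the Monge--Amp\`ere equation in $\cE^1$ \cite{GZ} show that $u$ is continuous.

The density of $\beta_u$ has the form $e^{\psi^+-\psi^-}$ with $\psi^\pm$ quasi-psh and $\psi^-=u$. For such densities, with $e^{-\psi^-}\in L^2$, a bounded solution has Laplacian $O(e^{-\psi^-})$ \cite[Appendix B]{BBEGZ}. So $u$ has bounded Laplacian. Outside the base locus the density is then positive and H\"older continuous. A psh solution with bounded Laplacian and such a density is locally $C^{2,\alpha}$ \cite{W}. Schauder theory makes $u$ smooth there, and $\omega_u>0$ follows from \eqref{eq:crit}.

\subsubsection*{Critical points and maximizers}
Let $u_0$ be critical, let $u_1\in\cH$, and let $u_t$ be the geodesic joining them. Since $\sup|u_t-u_0|=O(t)$ and $\cL$ is smooth on $C^0(X)$, (P2) gives
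\[
\cF(u_t)-\cF(u_0)\le\int_X(u_t-u_0)(\MA(u_0)-\beta_{u_0})+O(t^2)=O(t^2).
\]
By concavity $\cF(u_1)\le\cF(u_0)$, and by (P1) $u_0$ is a maximizer on $\cE^1$.

Conversely, let $u$ be a maximizer and $f$ a continuous function. As $\cL$ is increasing,
\[
\cE(P(u+tf))-\cL(u+tf)\le\cF(P(u+tf))\le\cF(u),
\]
with equality at $t=0$. Differentiating by (P2) gives \eqref{eq:crit}. This proves (a).

\subsubsection*{Uniqueness}
Along the geodesic joining two maximizers, $\cF$ is concave and hence constant. So $\cL$ is affine along it. The endpoints are continuous, and Proposition \ref{prop:equality} gives (b).

\subsubsection*{Coercivity}
An automorphism of $(X,L)$ changes each of $\cE$ and $\cL$ by a constant independent of $u$. For $\cE$ this is the cocycle property, and for $\cL$ it is a change of basis in the Gram determinant. Iterating the automorphism and its inverse, we see that $\cF$ is $G$-invariant as soon as it is bounded above.

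If \eqref{eq:coer} holds, there is therefore a maximizing sequence with $\sup u_j=0$ and $J(u_j)$ bounded. By (P1) any $L^1$-limit point is a maximizer.

Conversely, suppose that a maximizer exists, and work in $\{\cE=0\}$. By (b) the set $\cM$ of maximizers is a single orbit $G\cdot u_0$. We claim that
\[
\epsilon:=\inf\{\cF(u_0)-\cF(w):\ d_1(u_0,w)=2,\ d_1(w,\cM)\ge1\}>0 .
\]
Otherwise take such $w_j$ with $\cF(w_j)\to\cF(u_0)$. By (P3) and (P1) we may assume that $w_j\to w\in\cE^1$ in $L^1$. Then $\cE(w)\ge0$ and $\cF(w)=\cE(w)+\cF(u_0)$. Hence $\cE(w)=0$, so $w\in\cM$ and $d_1(w_j,w)\to0$. This is a contradiction.

Now let $u$ satisfy $\ell:=d_1(u,\cM)\ge2$. After acting by $G$ we may assume that $T:=d_1(u_0,u)\le\ell+1$. Let $w$ be the point at distance $2$ from $u_0$ on the geodesic to $u$. Then $d_1(w,\cM)\ge\ell-(T-2)\ge1$, and concavity gives
\[
\cF(u_0)-\cF(u)\ge\epsilon T/2\ge\epsilon\ell/2 .
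\]
Finally, $\inf_gJ(g\cdot u)\le Cd_1(u,\cM)+C'$ for every $u$, by (P3). This proves \eqref{eq:coer}. \qed

\subsection{Proof of Theorem \ref{thm:MT}}

Put $\kappa=N/(N+1)$ and fix a Riemannian distance on $X$. For compact $K\subset X$ let
\[
Z_K(u)=\int_{K^N}\prod_{i<j}\operatorname{dist}(x_i,x_j)^2\,e^{-\sum_iu(x_i)}\,dA^{\otimes N}.
\]
Call $K$ \emph{good} if, for some smooth real two-form $\mu$ of total mass one,
\begin{equation}\label{eq:good}
\log Z_K(u)\le\kappa\Dir(u)-N\int_Xu\,\mu+C\qquad\text{on }W^{1,2}(X).
\end{equation}
The Gram determinant in the theorem equals
\begin{equation}\label{eq:heine}
\frac1{N!}\int_{X^N}|\det s_i(x_j)|_h^2\,e^{-\sum_iu(x_i)}\,dA^{\otimes N}.
\end{equation}
The holomorphic section $\det s_i(x_j)$ vanishes on each of the distinct prime divisors $\{x_i=x_j\}$. It is locally divisible by the product of their equations, so \eqref{eq:heine} is at most $CZ_X(u)$. We must prove \eqref{eq:good} for $K=X$ and $\mu=dA$.

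\emph{Step 1: if \eqref{eq:good} holds for one $\mu$, it holds for all.}
Given $\mu'$, solve $\kappa\,dd^cf=N(\mu'-\mu)$ and apply \eqref{eq:good} to $u+f$. The left hand side changes by at most $N\sup|f|$. The right hand side becomes $\kappa\Dir(u)-N\int u\mu'$ plus a constant. (A similar translation is used in \cite[Section 2.4]{GS}.)

\emph{Step 2: the sphere is good.}
Take the monomial basis of $H^0(\PP^1,\mathcal O(N-1))$ with the Fubini--Study metric. By Vandermonde's formula, $|\det s_i(x_j)|_h$ is a constant times the product of the chordal distances. So \eqref{eq:good} follows from \cite[Corollary 3]{B}, which is the inequality of Theorem \ref{thm:MT} for these data and the round area form.

\emph{Step 3: compact subsets of unions of discs are good.}
Let $U\subset X$ be a finite union of small coordinate discs with disjoint closures, and let $K\subset U$ be compact. Identify $U$ conformally with a union of discs with disjoint closures in $\PP^1$. On $K$ the two distances are comparable, and so are the two area forms. On both surfaces choose $\mu$ to vanish on $U$, as Step 1 allows.

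Given $u$, normalize it so that $\int u\mu=0$. Write $u=v+w$, where $v\in W_0^{1,2}(U)$ and $w\in W^{1,2}(X)$ is harmonic in $U$. Then
\[
\Dir(u)=\Dir(v)+\Dir(w),\qquad\int_Xw\,\mu=0 .
\]
Extend $v$ by zero to $\PP^1$. Step 2 and the conformal invariance of $\Dir$ give $\log Z_K(v)\le\kappa\Dir(v)+C$. The mean value property and Poincar\'e's inequality give
\[
N\sup_K|w|\le C\Dir(w)^{1/2}\le\kappa\Dir(w)+C' .
\]
Since $\log Z_K(u)\le\log Z_K(v)+N\sup_K|w|$, we obtain \eqref{eq:good}.

\emph{Step 4: conclusion.}
Every point of $X^N$ lies in the interior of $K^N$ for some $K$ as in Step 3. So finitely many such sets $K_a^N$ cover $X^N$, and $Z_X\le\sum_aZ_{K_a}$. By Step 1 each $K_a$ satisfies \eqref{eq:good} with $\mu=dA$. Hence so does $X$.

\emph{Optimality.}
Take a coordinate disc $\{|z|<1\}$ centered at a point where the Wronskian of the $s_i$ is non-zero. Let $u_t=(N+1)\max\{\log|z|^2,-t\}$ on the disc and $u_t=0$ elsewhere. Then $\Dir(u_t)=(N+1)^2t/2$, and $\int u_t\,dA$ is bounded. Near the center $|\det s_i(z_j)|\ge c\prod_{i<j}|z_i-z_j|$. Restricting \eqref{eq:heine} to the set where all $|z_i|^2\le e^{-t}$ shows that, for large $t$, its logarithm is at least
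\[
N(N+1)t-\tfrac12N(N+1)t-C=\kappa\Dir(u_t)-C .
\]
This completes the proof. \qed

\subsection{Proofs of Corollary \ref{cor:curves} and Corollary \ref{cor:GS}}

In the first corollary $N=d+g-1$ and $\cE(u)=d^{-1}(\int u\omega_0-\Dir(u))$. Apply Theorem \ref{thm:MT} to $L+K_X$ with $dA=\omega_0/d$. It gives
\[
\cF(u)\le\Big(\frac1{d+g}-\frac1d\Big)\Dir(u)+C,
\]
with optimal coefficient. A maximizing sequence of mean zero is thus bounded in $W^{1,2}$. By Trudinger's inequality, weak convergence in $W^{1,2}$ implies convergence of $e^{\pm u}$ in every $L^p$. So a maximizer $u$ exists, and it solves $\omega_u=d\cdot\beta_u\ge0$. The right hand side is $e^{-u}$ times a smooth form, so $u$ is smooth by elliptic regularity. Since $G$ is trivial in positive genus, uniqueness follows from Lemma \ref{lem:H} and Theorem \ref{thm:main}. If $d\ge2$, then $L+K_X$ is globally generated and $\omega_u>0$.

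For the second corollary we use the anomaly formula \cite[Proposition 1]{GS}. Combined with Serre duality, it says that
\[
\log\frac{\det\Delta_u}{\det\Delta_0}=-\Dir(u)+\int_Xu\,\theta+\log\mathcal G_0(u)+\log\mathcal G_1(-u).
\]
Here $\theta$ is a smooth two-form independent of $u$. The terms $\mathcal G_0$ and $\mathcal G_1$ are the Gram determinants, as in Theorem \ref{thm:MT}, of orthonormal bases of $H^0(X,F)$ and $H^0(X,K_X-F)$. An empty determinant equals $1$.

The left hand side is unchanged by adding a constant to $u$, so assume $\int u\,dA=0$. Then $\|u\|_{L^1}\le C\Dir(u)^{1/2}$. Write $u=u_+-u_-$ for the decomposition into positive and negative parts. By monotonicity $\mathcal G_0(u)\le\mathcal G_0(-u_-)$ and $\mathcal G_1(-u)\le\mathcal G_1(-u_+)$. Since $\Dir(u_+)+\Dir(u_-)=\Dir(u)$, Theorem \ref{thm:MT} gives
\[
\log\mathcal G_0(u)+\log\mathcal G_1(-u)\le\frac m{m+1}\Dir(u)+C\big(1+\Dir(u)^{1/2}\big).
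\]
This proves the inequality. As before, the right hand side of the anomaly formula has a maximizer in $W^{1,2}$. It solves $dd^cu+\theta=e^{-u}\mu_0-e^u\mu_1$ with smooth forms $\mu_0,\mu_1$, and is therefore smooth. \qed

\subsection{Proof of Theorem \ref{thm:example}}

\emph{Step 1: a toric K\"ahler--Einstein manifold.}
Let $(\C^*)^3$ act on the variables $a,b\in\C^5$, $x,y\in\C^2$ and $w\in\C$ with the weights
\[
a:(1,0,0),\quad b:(0,1,0),\quad x:(1,-1,1),\quad y:(-1,1,1),\quad w:(0,0,1).
\]
Let $Z$ be the quotient of $\{(a,b,x,y):a\ne0,\ b\ne0,\ (x,y)\ne0\}$. It is a toric $\PP^3$-bundle over $\PP^4\times\PP^4$. The sections of $\mathcal O(i,j,l)$ are the polynomials in $a,b,x,y$ of weight $(i,j,l)$. The bundle $M=\mathcal O(1,1,1)$ is relatively ample and is generated by the sections $x_ib_jb_l$ and $y_ia_ja_l$. Hence
\[
-K_Z=\mathcal O(5,5,4)=4M+\mathcal O(1,1,0)
\]
is ample.

The anticanonical polytope consists of the exponents in $\R_{\ge0}^{14}$ of weight $(5,5,4)$. It is invariant under permutations within each group of variables and under $(a,x)\leftrightarrow(b,y)$. Its only invariant point is $(1,\dots,1)$, which is therefore the barycenter. This means that the Futaki invariant vanishes. By Wang--Zhu \cite{WZ}, $Z$ admits a K\"ahler--Einstein metric.

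\emph{Step 2: a double cover.}
Let $\pi:Y\to Z$ be the double cover
\[
w^2=x_1y_1+x_2y_2
\]
in the total space of $A=\mathcal O(0,0,1)$. The branch divisor $B$ is a bundle of smooth quadric surfaces. So $Y$ and the ramification divisor $R=\{w=0\}$ are smooth and connected. The line bundle $L_Y=-\pi^*K_Z$ is ample, and $L_Y+K_Y=\pi^*A$. No monomial in $a,b,x,y$ has weight $(0,0,1)$. Therefore
\begin{equation}\label{eq:rigid}
H^0(Y,L_Y+K_Y)=H^0(Z,A)\oplus H^0(Z,\mathcal O)=\C s,
\end{equation}
where $s$ is the Jacobian of $\pi$, whose divisor is $R$.

Let $\chi$ be a K\"ahler--Einstein weight on $-K_Z$, so that $(dd^c\chi)^{11}$ is proportional to the volume form $e^{-\chi}$. Pulling back gives
\begin{equation}\label{eq:pull}
(dd^c\pi^*\chi)^{11}=\mathrm{const}\cdot|s|^2e^{-\pi^*\chi}.
\end{equation}

\emph{Step 3: a finite group with no invariant vector fields on $Y$.}
Let $\Gamma$ be the finite group of linear transformations of the variables generated by the signed permutations of the $a_j$ and by
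\[
\sigma:(a,x)\leftrightarrow(b,y),\qquad\tau:(x_1,y_1)\mapsto(-x_1,-y_1),\qquad\iota:w\mapsto-w .
\]
It acts on $Y$ and $Z$, and $\pi$ is equivariant. So it acts naturally on $L_Y$, and $s$ is invariant.

Consider a $\Gamma$-invariant holomorphic vector field on $Y$. Being $\iota$-invariant, it descends to a field on $Z$ tangent to $B$. Every holomorphic vector field on $Z$ comes from a weight-preserving derivation of $\C[a,b,x,y]$ \cite{C}. By inspection of the weights, such a derivation acts linearly on each of $a,b,x,y$ separately, by matrices $T_a,T_b,T_x,T_y$. After averaging we may assume that it is $\Gamma$-invariant.

The signed permutations force $T_a$ to be scalar. Invariance under $\sigma$ gives $T_b=T_a$ and $T_y=T_x$. Invariance under $\tau$ gives $T_x=\operatorname{diag}(\lambda_1,\lambda_2)$. The derivation sends $x_1y_1+x_2y_2$ to $2\lambda_1x_1y_1+2\lambda_2x_2y_2$, so tangency to $B$ gives $\lambda_1=\lambda_2$. The derivation then belongs to the Lie algebra of $(\C^*)^3$, and the vector field is zero.

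On the other hand, the automorphisms $g_c:(x_1,y_1)\mapsto(cx_1,cy_1)$, $c>0$, of $Z$ commute with $\Gamma$. By the theorems of Matsushima and Bando--Mabuchi \cite{BM}, the holomorphic isometry group of a K\"ahler--Einstein metric is a maximal compact subgroup of $\Aut(Z)$. Every finite subgroup is conjugate into it, so we can choose $\chi$ to be $\Gamma$-invariant. Then all $\chi_c=g_c^*\chi$ are $\Gamma$-invariant K\"ahler--Einstein weights.

\emph{Step 4: the example.}
Choose a curve $\Sigma$ of sufficiently large genus, at least two, and a connected unramified Galois cover $p:S\to\Sigma$ with group $\Gamma$. Let $L_\Sigma$ be a line bundle of degree two, with the critical weight $\psi$ given by Corollary \ref{cor:curves}. Put
\[
X=(Y\times S)/\Gamma .
\]
The action is free, so $X$ is a projective manifold of dimension $12$. The bundle $L_Y\boxtimes p^*L_\Sigma$ descends to an ample line bundle $L$ on $X$. Since $S$ has no holomorphic vector fields, Step 3 gives $H^0(X,T_X)=H^0(Y,T_Y)^\Gamma=0$. By \eqref{eq:rigid},
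\[
H^0(X,L+K_X)=s\otimes p^*H^0(\Sigma,L_\Sigma+K_\Sigma).
\]
As $L_\Sigma+K_\Sigma$ is globally generated, the base locus is the smooth connected divisor $(R\times S)/\Gamma$.

The smooth semipositive weight $\pi^*\chi_c+p^*\psi$ descends to a weight $\psi_0+u_c$ on $L$. The pull-back of $\beta_{u_c}$ to $Y\times S$ is a constant times the product of $|s|^2e^{-\pi^*\chi_c}$ and $p^*\beta_\psi$. By \eqref{eq:pull} and the choice of $\psi$, it is proportional to the pull-back of $\MA(u_c)$. Both measures have mass one on $X$. So $u_c$ is critical, and hence a maximizer by Theorem \ref{thm:main}(a).

As $c\to\infty$, the measures $g_c^*(dd^c\chi)^{11}$ concentrate on $\{x_1=y_1=0\}$. In particular no $g_c$ with $c\ne1$ preserves $dd^c\chi$, so the $u_c$ are distinct modulo constants. Normalize them by $\sup u_c=0$. Then $\MA(u_c)=\beta_{u_c}\le e^{-u_c}\beta_0$. If $J(u_c)$ were bounded, (P1) would bound the densities of $\MA(u_c)$ in $L^2$. This contradicts the concentration. \qed

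\section{The large tensor power limit: proof of Theorem \ref{thm:largek}}

For $u\in\cH$ let $\beta_k(u)$ be the Bergman measure of the weight $k(\psi_0+u)$ on $kL$. Put $\rho_k(u)=\beta_k(u)/\MA(u)$ and $N_k=h^0(kL+K_X)$. We write $H^r$ for the $L^2$-Sobolev spaces, and $H_0^r$ for the real functions in $H^r$ of mean zero with respect to $\MA(0)$.

Given a K\"ahler metric, let $\cD v=\db\nabla^{1,0}v$. Holomorphic gradient vector fields lift to $L$ \cite[Lemma 12]{Do}. So by hypothesis the kernel of $\cD$ for $\omega_0$ consists of the constants.

\subsection{Approximate solutions}

The Bergman kernel expansion, with the auxiliary bundle $K_X$ metrized by $\omega_u$, gives
\[
\rho_k(u)\sim1+\sum_{j\ge1}k^{-j}a_j(u)
\]
in $C^\infty$. It is uniform for $u$ in $C^\infty$-bounded sets on which $\omega_u\ge\omega_0/2$; see \cite[Section 4.1]{MM}. The $a_j$ depend smoothly on $u$, and $a_1$ is a non-zero multiple of the scalar curvature minus its average. Thus $a_1(0)=0$. The differential of $a_1$ at $0$ is a non-zero multiple of the Lichnerowicz operator $\cD^*\cD$, which is invertible on functions of mean zero.

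As in \cite{Do}, we can now choose smooth $f_1,f_2,\dots$ of mean zero such that, for every $m$,
\begin{equation}\label{eq:approx}
\tilde u:=\sum_{j=1}^mk^{-j}f_j\quad\text{satisfies}\quad\rho_k(\tilde u)=1+O(k^{-m-2})\ \text{ in }C^\infty .
\end{equation}
Indeed, suppose that $f_1,\dots,f_{m-1}$ have been chosen. The coefficient of $k^{-m-1}$ in the error has mean zero, because $\int(\rho_k-1)\MA=0$. Adding $k^{-m}f_m$ changes this coefficient by $(da_1)_0f_m$ and leaves the earlier ones unchanged. So we can cancel it.

Fix $m$ and let $\phi=\psi_0+\tilde u$. We use the K\"ahler metric $\phi_{p\bar q}$ and its Laplacian $\Delta=\phi^{p\bar q}\partial_p\partial_{\bar q}$. These converge smoothly as $k\to\infty$. Define
\[
\Phi(w)=\frac{\MA(\tilde u+w)-\beta_k(\tilde u+w)}{\MA(0)},\qquad\mathcal A=d\Phi_0 .
\]
Below, $k$ is large. The constants $c,C>0$ may depend on $m$ and on Sobolev indices, but not on $k$.

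\subsection{A lower bound on the Hessian}

\begin{prop}\label{prop:hess}
For all smooth real $v$ of mean zero,
\[
-\int_Xv\,\mathcal Av\,\MA(0)\ge\frac ck\|v\|_{H^1}^2 .
\]
\end{prop}

\begin{proof}
Let $(s_i)$ be orthonormal for $k\phi$, and put $\rho=\rho_k(\tilde u)$ and $W=\nabla^{1,0}v$. By integration by parts and \eqref{eq:L2}, the left hand side equals
\begin{equation}\label{eq:hess}
\int_X|W|^2\MA(\tilde u)-\frac k{N_k}\sum_i\|\Pi^\perp(vs_i)\|^2 .
\end{equation}
Let $T$ be the $\db$-operator on sections of $T_X\otimes(kL+K_X)$. By \eqref{eq:BK}, the Dolbeault Laplacian $\Box$ on $(kL+K_X)$-valued $(0,1)$-forms corresponds to $T^*T+k$. The form $\db(vs_i)$ corresponds to $Ws_i$, and
\[
\|\Pi^\perp(vs_i)\|^2=\langle\Box^{-1}\db(vs_i),\db(vs_i)\rangle .
\]
Hence \eqref{eq:hess} equals
\begin{equation}\label{eq:hess2}
\int_X|W|^2(1-\rho)\MA(\tilde u)+E,\qquad E:=\frac1{N_k}\sum_ie(Ws_i),
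\end{equation}
where $e(\xi)=\|\xi\|^2-k\langle(T^*T+k)^{-1}\xi,\xi\rangle$.

Write $\xi=(T^*T+k)\zeta$. Then $e(\xi)=\|T^*T\zeta\|^2+k\|T\zeta\|^2$. For any smooth $\eta$ we also have $\langle T\xi,\eta\rangle=\langle T^*T\zeta,T^*\eta\rangle+k\langle T\zeta,\eta\rangle$. By Cauchy--Schwarz,
\begin{equation}\label{eq:dual}
|\langle T\xi,\eta\rangle|^2\le e(\xi)\big(\|T^*\eta\|^2+k\|\eta\|^2\big).
\end{equation}

Let $\nu$ be a smooth $T_X$-valued $(0,1)$-form, and take $\eta_i=\rho^{-1}\nu\otimes s_i$. Since $T(Ws_i)=\cD v\otimes s_i$,
\[
\frac1{N_k}\sum_i\langle T(Ws_i),\eta_i\rangle=\int_X\langle\cD v,\nu\rangle\MA(\tilde u).
\]
Use the pointwise norm $|s|_k^2=|s|^2e^{-k\phi}/\MA(\tilde u)$ and its Chern connection $\nabla$, whose curvature is $O(k)$. The Bochner formula for holomorphic sections gives
\[
\frac1{N_k}\sum_i|\nabla s_i|_k^2=\Delta\rho+O(k)\rho\le Ck .
\]
As $\rho\to1$ smoothly, it follows that
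\[
\frac1{N_k}\sum_i\big(\|T^*\eta_i\|^2+k\|\eta_i\|^2\big)\le Ck\|\nu\|_{H^1}^2 .
\]
Apply \eqref{eq:dual} for each $i$, use Cauchy--Schwarz in the sum, and take the supremum over $\nu$. We obtain $\|\cD v\|_{H^{-1}}^2\le CkE$.

For the limit metric, ellipticity and the triviality of the kernel give
\[
\|v\|_{H^1}\le C\|\cD^*\cD v\|_{H^{-3}}\le C'\|\cD v\|_{H^{-1}}.
\]
The resulting bound persists for large $k$, because the operators $\cD:H^1\to H^{-1}$ converge in norm. So $E\ge ck^{-1}\|v\|_{H^1}^2$. By \eqref{eq:approx}, the first term in \eqref{eq:hess2} is $O(k^{-2})\|v\|_{H^1}^2$.
\end{proof}

\subsection{Perturbation to an exact solution}

Fix an integer $r>n$, so that $H^r$ is a Banach algebra contained in $C^0$. Regard $\Phi$ as a map $H_0^{r+2}\to H_0^r$. We claim that there is an exponent $p\ge1$, depending on $n$ and $r$ but \emph{not on $m$}, such that
\begin{equation}\label{eq:poly}
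\|\mathcal A^{-1}\|\le Ck^p,\qquad\|d^2\Phi_w\|\le Ck^p\quad\text{for }\|w\|_{H^{r+2}}\le1/k .
\end{equation}

Let $b$ be the matrix of functions $b_{ij}=s_i\bar s_je^{-k\phi}/\MA(0)$. On balls of radius $1/k$ the local weight $k\phi$ has bounded oscillation. Cauchy's estimates on such balls give $\|b_{ij}\|_{C^r}\le Ck^{2n+r}$. Moreover $N_k=O(k^n)$, and
\[
\frac{\beta_k(\tilde u+w)}{\MA(0)}=\frac{e^{-kw}}{N_k}\operatorname{tr}\big(M(w)^{-1}b\big),\qquad M(w)=\int_Xb\,e^{-kw}\MA(0).
\]
If $\|w\|_{H^{r+2}}\le1/k$, then $e^{-kw}$ is bounded in $H^r$ and the matrices $M(w)^{\pm1}$ are bounded in operator norm. Differentiating the formula twice gives a polynomial bound on the second differential of this term. The Monge--Amp\`ere term has bounded second differential. This proves the second estimate in \eqref{eq:poly}.

Put $\lambda=\MA(\tilde u)/\MA(0)$. Differentiating once shows that $\mathcal A-\lambda\Delta$ has norm at most $Ck^{p'}$ on $H^j$ for $0\le j\le r$, with $p'=p'(n,r)$. So $\mathcal A:H_0^{r+2}\to H_0^r$ is a compact perturbation of an isomorphism, and
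\[
\|v\|_{H^{j+2}}\le C\big(\|\mathcal Av\|_{H^j}+k^{p'}\|v\|_{H^j}\big),\qquad0\le j\le r .
\]
Proposition \ref{prop:hess} gives $\|v\|_{H^1}\le Ck\|\mathcal Av\|_{L^2}$. Hence $\mathcal A$ is invertible, and iterating the last display proves the first estimate in \eqref{eq:poly}.

Now take $m\ge3p$. By \eqref{eq:approx},
\[
\varrho:=2\|\mathcal A^{-1}\Phi(0)\|_{H^{r+2}}=O(k^{p-m-2}),
\]
so $\varrho\le1/k$ for large $k$. On the ball of radius $\varrho$, the map $w\mapsto w-\mathcal A^{-1}\Phi(w)$ has Lipschitz constant $O(k^{2p}\varrho)=o(1)$. It is therefore a contraction of this ball. Its fixed point $w$ satisfies $\Phi(w)=0$.

The function $u_k=\tilde u+w$ is small in $C^2$, so $\omega_{u_k}>0$, and $k(\psi_0+u_k)$ is critical. For large $k$ the bundle $kL+K_X$ is globally generated. The group $\Aut_0(X,kL)$ has the same Lie algebra as $\Aut_0(X,L)$, so it is trivial. By Theorem \ref{thm:main}, $u_k$ is smooth and is the only solution of mean zero. In particular it does not depend on $r$ or $m$. We have shown that
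\[
\Big\|u_k-\sum_{j=1}^mk^{-j}f_j\Big\|_{H^{r+2}}=O(k^{p-m-2})
\]
for every $r>n$ and every $m\ge3p$. Since $p$ is independent of $m$, this is the asserted expansion. \qed

\begin{thebibliography}{99}

\bibitem{BM} S. Bando, T. Mabuchi, \emph{Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Algebraic Geometry (Sendai, 1985), Adv. Stud. Pure Math. 10 (1987), 11--40.

\bibitem{B} R. J. Berman, \emph{Analytic torsion, vortices and positive Ricci curvature}, arXiv:1006.2988.

\bibitem{B2} R. J. Berman, \emph{Sharp asymptotics for Toeplitz determinants and convergence towards the Gaussian free field on Riemann surfaces}, Int. Math. Res. Not. (2012); arXiv:1106.4902.

\bibitem{BBEGZ} R. J. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019), 27--89.

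\bibitem{BBGZ} R. J. Berman, S. Boucksom, V. Guedj, A. Zeriahi, \emph{A variational approach to complex Monge--Amp\`ere equations}, Publ. Math. IH\'ES 117 (2013), 179--245.

\bibitem{Bo1} B. Berndtsson, \emph{Positivity of direct image bundles and convexity on the space of K\"ahler metrics}, J. Differential Geom. 81 (2009), 457--482.

\bibitem{Bo2} B. Berndtsson, \emph{A Brunn--Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. 200 (2015), 149--200.

\bibitem{C} D. A. Cox, \emph{The homogeneous coordinate ring of a toric variety}, J. Algebraic Geom. 4 (1995), 17--50.

\bibitem{Da} T. Darvas, \emph{The Mabuchi geometry of finite energy classes}, Adv. Math. 285 (2015), 182--219.

\bibitem{DR} T. Darvas, Y. A. Rubinstein, \emph{Tian's properness conjectures and Finsler geometry of the space of K\"ahler metrics}, J. Amer. Math. Soc. 30 (2017), 347--387.

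\bibitem{Do} S. K. Donaldson, \emph{Scalar curvature and projective embeddings, I}, J. Differential Geom. 59 (2001), 479--522.

\bibitem{Fa} H. Fang, \emph{On a multi-particle Moser--Trudinger inequality}, Comm. Anal. Geom. 12 (2004), 1155--1172.

\bibitem{Fo} L. Fontana, \emph{Sharp borderline Sobolev inequalities on compact Riemannian manifolds}, Comment. Math. Helv. 68 (1993), 415--454.

\bibitem{GS} H. Gillet, C. Soul\'e, \emph{Upper bounds for regularized determinants}, Comm. Math. Phys. 199 (1998), 99--115.

\bibitem{GZ} V. Guedj, A. Zeriahi, \emph{The weighted Monge--Amp\`ere energy of quasiplurisubharmonic functions}, J. Funct. Anal. 250 (2007), 442--482.

\bibitem{HTW} Y. He, J. Testorf, X. Wang, \emph{Ross--Witt Nystr\"om correspondence and Ohsawa--Takegoshi extension}, arXiv:2311.03840.

\bibitem{K} S. Ko\l odziej, \emph{The complex Monge--Amp\`ere equation}, Acta Math. 180 (1998), 69--117.

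\bibitem{LSWZ} Y. Li, H. Sun, Z. Wang, X. Zhou, \emph{A solution to Berndtsson's problem and uniqueness of twisted KE currents}, arXiv:2609.18141.

\bibitem{MM} X. Ma, G. Marinescu, \emph{Holomorphic Morse inequalities and Bergman kernels}, Progress in Mathematics 254, Birkh\"auser, 2007.

\bibitem{WZ} X.-J. Wang, X. Zhu, \emph{K\"ahler--Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math. 188 (2004), 87--103.

\bibitem{W} Y. Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge--Amp\`ere equations}, Math. Res. Lett. 19 (2012), 939--946.

\end{thebibliography}

\end{document}
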